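\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,esint}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\va}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The $W^{2,1}$ estimate for stationary harmonic maps}
\author{Claude}
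\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the energy of a stationary harmonic map controls the local $L^1$ norm of its Hessian, for Euclidean domains of every dimension and for every closed target. This confirms a conjecture of Lin and Rivi\`ere [Duke Math. J., 2002]. More generally, we bound the $k$-th derivatives in $L^{2/k}$ for all $k$, and these exponents are optimal. As an application, we obtain a no-neck theorem in higher dimensions and a short proof of the energy identity of Naber and Valtorta. The argument rests on the subharmonicity of the limiting variance of the energy on two-dimensional slices.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main results}
Let $N\subset\R^d$ be a smooth closed submanifold with second fundamental form $\mathrm{II}$, and let $\Omega\subset\R^n$ be open, with $n\geq3$. A map $u\in H^1(\Omega;N)$ is weakly harmonic if
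\begin{equation}\label{eq:hm}
 \Delta u=\mathrm{II}_u(\nabla u,\nabla u)\quad\text{in }\mathcal D'(\Omega).
\end{equation}
It is a stationary harmonic map if it is also critical for variations of the domain, that is,
\begin{equation}\label{eq:stat}
 \dv\left(|\nabla u|^2I-2\nabla u\otimes\nabla u\right)=0\quad\text{in }\mathcal D'(\Omega).
\end{equation}

Evans \cite{Evans} and Bethuel \cite{Bethuel} proved that such a map is smooth outside a closed set $\Sing(u)$ with $\cH^{n-2}(\Sing(u))=0$. Jiang, Li and Yu \cite{JLY} recently showed that this set can have dimension $n-2$. Sequences with bounded energy may lose compactness, and Lin \cite{Lin} proved that the lost energy is carried by an $(n-2)$-rectifiable set.

Lin and Rivi\`ere \cite{LR} found that a finer analysis of this concentration becomes possible once the Hessian is bounded in $L^1$. Such a bound controls the gradient in the Lorentz space $L^{2,1}$ on planar slices. The same mechanism drives the theory of stationary solutions of the Liouville equation $-\Delta u=e^u$, developed by Da Lio \cite{DaLio} for $n=3$ and by Fu, Wang, Wang and Wu \cite{FWWW} for all $n$. In \cite{FWWW} the Hessian bound is derived from an $L\log L$ estimate for $e^u$, and both the small-energy regularity and the blow-up analysis are built on it.

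For \eqref{eq:hm} there is no $L\log L$ estimate, see Section~\ref{sec:examples}. Lin and Rivi\`ere obtained the Hessian bound for round spheres, where the nonlinearity has a div--curl structure, and conjectured it for every target. We refer to \cite[Section~1.1]{NVenergy} for an account of this $W^{2,1}$ conjecture. It was proved for two-dimensional domains by Lamm and Sharp \cite{LS}, and its Yang--Mills analogue was proved by Naber and Valtorta \cite{NVYM}. For harmonic maps, Naber and Valtorta \cite{NVenergy} established its main consequence, the energy identity, by a method which leaves the conjecture itself open.

Our first result proves the conjecture.

\begin{thm}[$W^{2,1}$ estimate]\label{thm:main}
Let $u\in H^1(B_2;N)$ be a stationary harmonic map with $\int_{B_2}|\nabla u|^2\dd x\leq\Lambda$. Then $u\in W^{2,1}(B_1;\R^d)$ and
\[
 \int_{B_1}|\nabla^2u|\dd x\leq C(n,N,\Lambda).
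\]
\end{thm}

This is one member of a family of estimates. Following Cheeger and Naber \cite{CN}, define the regularity scale at a regular point $x\in B_{3/2}$ by
\[
 r_u(x)=\sup\left\{r\in(0,\tfrac12]:u\text{ is smooth on }B_r(x)\text{ and }|\nabla u|\leq r^{-1}\text{ there}\right\}.
\]
Extended by zero on $\Sing(u)$, it is a $1$-Lipschitz function.

\begin{thm}[Estimates of all orders]\label{thm:all}
Under the hypotheses of Theorem~\ref{thm:main}, for every integer $k\geq1$ and every $p>0$,
\begin{equation}\label{eq:all}
 \int_{B_1\setminus\Sing(u)}\left(r_u^k|\nabla^ku|\right)^p\frac{\dd x}{r_u^2}\leq C(n,N,\Lambda,k,p).
\end{equation}
In particular,
\[
 \int_{B_1\setminus\Sing(u)}|\nabla^ku|^{\frac2k}\dd x\leq C(n,N,\Lambda,k).
\]
\end{thm}

The exponents $p<1$ say more about bubbling than Theorem~\ref{thm:main} does. Write $m=n-2$ and $x=(z,y)\in\R^m\times\R^2$, and let $D_r\subset\R^2$ be the disc of radius $r$. After rescaling at a typical concentration point, every bubbling sequence satisfies the hypothesis of the next theorem, see Corollary~\ref{cor:identity}.

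\begin{thm}[No necks]\label{thm:neck}
Let $u_j:B_2\to N$ be stationary harmonic maps with bounded energy such that
\[
 |\nabla u_j|^2\dd x\wto\Theta\,\cH^m\llcorner\{y=0\}\quad\text{in }B_2
\]
for a constant $\Theta>0$. For every $\gamma>0$ there are sets $G_j\subset B^m_{1/2}$ with $\limsup_j|B^m_{1/2}\setminus G_j|\leq\gamma$ and with the following property. If $z_j\in G_j$, then along a subsequence there are a point $c\in N$, finitely many non-constant harmonic maps $\Phi_l:S^2=\R^2\cup\{\infty\}\to N$, centers $a_j^l\to0$ and scales $\lambda_j^l\to0$ such that
\begin{equation}\label{eq:tree}
 u_j(z_j,\cdot)-\sum_l\left[\Phi_l\left(\frac{\cdot-a^l_j}{\lambda^l_j}\right)-\Phi_l(\infty)\right]\to c\quad\text{in }W^{2,1}(D_{1/2}).
\end{equation}
In particular the convergence is uniform, and $\Theta=\sum_l\int_{\R^2}|\nabla\Phi_l|^2\dd y$.
\end{thm}

\begin{rem}
We add some comments on these results.
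\begin{enumerate}
\item The exponent $2/k$ cannot be raised, and \eqref{eq:all} is false for $p=0$, see Section~\ref{sec:examples}.
\item The proof also bounds $\nabla^2u$ in the local Hardy space, see Corollary~\ref{cor:hardy}. For spheres this follows from the div--curl lemma \cite{CLMS}. Here stationarity replaces the symmetry of the target.
\item The formula for $\Theta$ is the theorem of \cite{NVenergy}, which we do not use. The uniform convergence in \eqref{eq:tree} extends to higher dimensions the no-neck theorems for surfaces of Parker \cite{Parker} and Qing and Tian \cite{QT}.
\item We treat Euclidean domains only. The constants come from compactness arguments and are not explicit.
\end{enumerate}
\end{rem}

\subsection{Difficulties and strategies}
Small-energy regularity and a covering argument give $|\{r_u<r\}\cap B_1|\leq Cr^2$. Thus each dyadic range of $r_u$ contributes a bounded amount to \eqref{eq:all}, and the problem is to sum over the scales. We measure the contribution of a ball by the height excess
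\begin{equation}\label{eq:beta}
 \beta(x,r)^2=\min_L\ r^{-n}\int_{B_r(x)}\dist(\cdot,L)^2|\nabla u|^2,
\end{equation}
where $L$ ranges over the affine $m$-planes. We show that $r^m\beta^p$ is summable over the dyadic balls that carry a definite amount of energy. The monotonicity formula is a quadratic identity, and it is suited to $p=2$, as in \cite{NVReif}. Theorem~\ref{thm:main} needs $p=1$.

A decay estimate for $\beta$ would be enough, but it fails for a single thin bubble, whose excess grows as the radius shrinks. We prove instead that a small excess decays in one of the two directions. To do so, we divide by the excess and pass to the limit. Away from the plane we obtain a harmonic function $v$, which may have a singularity of the form $q(z)\log|y|$. This logarithm is what could produce a neck. Near the plane we regard the energy on each slice $\{z\}\times\R^2$ as a mass distribution, and obtain a limiting barycenter $f(z)$ and a limiting variance $\sigma(z)$. Stationarity shows that $f$ is harmonic, that $\sigma$ is subharmonic, and that $\|q\|_{L^2}^2\leq C\|\sigma\|_{L^1}$ in the interior.

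If $\sigma$ is small, the excess therefore decays toward smaller scales. If not, subharmonicity forces $\sigma$ to be large on a set of definite measure. The variances converge in measure, so a definite fraction of the actual slices have large variance. On such a slice the variance is at most $C\sum_s s^2\beta(x_s,s)^2$, with suitable centers $x_s$ and much smaller radii $s$. The excess is then a small multiple of its values at smaller scales. This inequality holds slice by slice, so we may raise it to any power before integrating. This is the reason why every $p>0$ is allowed.

Several ingredients have earlier sources. The normalization by the excess follows Allard \cite{Allard72}, and the subharmonicity of $\sigma$ parallels that of the squared modulus of Almgren's multivalued harmonic functions \cite{Almgren}. Convergence in measure comes from Allard's strong constancy lemma \cite{Allard86}, which is applied to slice energies in \cite[Section~3.3]{FWWW}; we apply it also to the first and second moments. The choice of good slices is due to Lin \cite{Lin}. A Pohozaev identity controls the logarithmic term on surfaces, see \cite{Yin}, and the corresponding radial energy is the central difficulty of \cite{NVenergy}. Our two-sided inequality plays the role of the three-annulus lemmas in \cite{Simon,QT}.

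\subsection{Organization of this paper}
Section~\ref{sec:prelim} recalls the known regularity theory and proves the auxiliary lemmas. Section~\ref{sec:dich} contains the dichotomy for the excess. In Section~\ref{sec:proof} we sum it over all scales and prove Theorems~\ref{thm:main} and~\ref{thm:all}. Section~\ref{sec:examples} shows that the estimates are sharp, and Section~\ref{sec:blowup} proves Theorem~\ref{thm:neck}.

\subsection{Notations and conventions}
\begin{itemize}
\item We keep $m=n-2$ and $x=(z,y)$. Open balls in $\R^n$, $\R^m$ and $\R^2$ are denoted by $B_r(x)$, $B^m_r(z)$ and $D_r(y)$, and the center is omitted when it is zero. We put $\cC_r=B_r^m\times D_r$ and $\omega_m=|B_1^m|$.
\item The indices $i,i'$ refer to $z$, the indices $\alpha,\alpha'$ refer to $y$, and they are summed when repeated. The derivatives along the unit radial and angular vectors of the $y$-plane are $\partial_r$ and $\partial_\tau$.
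\item For a map $u$ we write
\[
 A=\nabla u\otimes\nabla u,\quad e=\tr A=|\nabla u|^2,\quad T=eI-2A,\quad \mu=e\dd x,
\]
and $\theta(x,r)=r^{-m}\mu(B_r(x))$. The entries of the $n\times n$ matrix $A$ are the inner products of the partial derivatives of $u$. These objects carry an index $j$ when they belong to a map $u_j$.
\item Pointwise statements refer to the smooth representative on the regular set. The constants $C_n$ depend only on $n$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Monotonicity and small-energy estimates}
We use two classical facts about a stationary harmonic map on $B_R(x)$. The first is the monotonicity formula \cite{Price}: for $0<r<R$,
\begin{equation}\label{eq:mono}
 \theta(x,R)-\theta(x,r)=2\int_{B_R(x)\setminus B_r(x)}\frac{|(x'-x)\cdot\nabla u(x')|^2}{|x'-x|^n}\dd x'.
\end{equation}
The second is small-energy regularity \cite{Bethuel,Schoen}: there is $\va_0=\va_0(n,N)>0$ such that
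\begin{equation}\label{eq:epsreg}
 \theta(x,R)\leq2\va_0\quad\Longrightarrow\quad u\in C^\infty(B_{R/2}(x)),\quad\sup_{B_{R/2}(x)}R^k|\nabla^ku|\leq C(n,N,k).
\end{equation}

The definition \eqref{eq:beta} gives
\begin{equation}\label{eq:betatriv}
 \beta(x,r)^2\leq\theta(x,r),\qquad\beta(x',s)\leq(r/s)^{\frac n2}\beta(x,r)\quad\text{if }B_s(x')\subset B_r(x).
\end{equation}
On a ball with small energy, the excess controls all derivatives.

\begin{lem}\label{lem:linear}
If $\theta(x,r)\leq2\va_0$, then $\sup_{B_{r/4}(x)}r^k|\nabla^ku|\leq C(n,N,k)\beta(x,r)$ for all $k\geq1$.
\end{lem}
\begin{proof}
Take $x=0$ and $r=1$. Let $g\geq0$ be smooth with $\Delta g\geq-Kg$ on $B_{1/2}$, and let $d_L=\dist(\cdot,L)$ for an affine $m$-plane $L$. The local maximum principle \cite[Theorem~9.20]{GT} and H\"older's inequality give
\begin{equation}\label{eq:wmean}
 \sup_{B_{1/3}}g\leq C\Big(\int_{B_{1/2}}g^{\frac13}\Big)^3\leq C\Big(\int_{B_{1/2}}d_L^{-1}\Big)^2\int_{B_{1/2}}d_L^2\,g\leq C(n,K)\int_{B_{1/2}}d_L^2\,g,
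\end{equation}
because $L$ has codimension two. By \eqref{eq:epsreg} and the Bochner formula, this applies to $g=e$. Differentiating \eqref{eq:hm} shows that $\nabla u$ solves a homogeneous linear elliptic system whose coefficients are bounded in every $C^k$ norm. Interior estimates give the higher derivatives.
\end{proof}

Suppose that $\dist(x,L)\geq2s$ and $\int_{B_s(x)}\dist(\cdot,L)^2\dd\mu\leq\eta^2\leq\va_0s^n$. Then $\theta(x,s)\leq s^{-n}\eta^2\leq\va_0$, and the lemma gives
\begin{equation}\label{eq:away}
 |\nabla^ku(x)|\leq C(n,N,k)\,s^{-k-\frac n2}\,\eta\qquad(k\geq1).
\end{equation}

We also need a weighted Poincar\'e inequality.

\begin{lem}\label{lem:poincare}
For every $w\in H^1(\cC_R;\R^d)$ there is $c\in\R^d$ with
\[
 \int_{\cC_R}|w-c|^2\leq C_n\int_{\cC_R}|y|^2|\nabla w|^2.
\]
\end{lem}
\begin{proof}
Take $R=1$ and let $c$ be the mean of $w$ on $\cC_1\cap\{|y|>\frac12\}$, where the usual Poincar\'e inequality applies. Put $g=\chi(y)(w-c)$, with $\chi\in C_c^\infty(D_1)$ equal to one on $D_{1/2}$. The identity $2\int|g|^2=-\int y\cdot\nabla_y|g|^2$ gives $\|g\|_2\leq\|y\cdot\nabla_yg\|_2$. The term containing $\nabla\chi$ is supported in $\{|y|\geq\frac12\}$ and is already controlled.
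\end{proof}

\subsection{Limits carried by a plane}
The following description of flat limits is essentially contained in \cite{Lin}.

\begin{lem}\label{lem:flat}
Let $u_j$ be stationary harmonic maps on a ball $U$, with $A_j\dd x\wto A$ and $\mu=\tr A\neq0$. Suppose that $\mu$ is supported in an affine subspace $L$ parallel to a linear subspace $V$. Assume either that $\dim V=m$, or that $A\xi=0$ for all $\xi\in V$. Then both properties hold, and
\[
 \mu=\Theta\,\cH^m\llcorner(L\cap U),\qquad A=\tfrac12\Pi_{V^\perp}\,\mu,\qquad\omega_m\Theta\geq2\va_0,
\]
where $\Theta$ is a constant and $\Pi$ denotes orthogonal projection.
\end{lem}
\begin{proof}
The measure $T=\mu I-2A$ is divergence free and supported in $L$. Given $\nu\in V^\perp$, let $g$ be the affine function with gradient $\nu$ that vanishes on $L$. Testing with $gX$ for $X\in C_c^\infty(U;\R^n)$ gives $T\nu=0$, that is, $A\nu=\frac12\mu\nu$. Hence
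\[
 \mu=\tr A=\tfrac12(n-\dim V)\mu+\tr(A|_V).
\]
Since $A\geq0$ and $\mu\neq0$, each of the two assumptions implies the other, and the formula for $A$ follows. Now $T=\Pi_V\mu$, so $\mu$ is a measure with zero gradient on the connected set $L\cap U$. This gives the formula for $\mu$. If $\omega_m\Theta<2\va_0$, then \eqref{eq:epsreg} bounds $|\nabla u_j|$ near a point of $L\cap U$ for large $j$. This is impossible because $\mu$ is singular there.
\end{proof}

\subsection{Compactness of slice integrals}
Let $u$ be stationary on $\cC_R$ and let $g\in C_c^\infty(D_R)$. Multiplying the $i$-th row of \eqref{eq:stat} by $g(y)$ and integrating in $y$ gives
\begin{equation}\label{eq:slice}
 \partial_i\int ge\dd y=2\,\partial_{i'}\int gA_{ii'}\dd y-2\int\partial_\alpha g\,A_{i\alpha}\dd y\quad\text{in }\mathcal D'(B^m_R).
\end{equation}
We combine this with a version of the strong constancy lemma of \cite{Allard86}. Compare \cite{DDG} and \cite[Lemma~3.5]{FWWW}.

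\begin{lem}\label{lem:allard}
Let $U\subset\R^m$ be a ball and suppose that $\nabla F_j=\dv E_j+Y_j$ in $\mathcal D'(U)$, where $F_j$ and $Y_j$ are bounded in $L^1(U)$ and $E_j\to0$ in $L^1(U)$. Then a subsequence of $F_j$ converges to a function $F\in L^1(U)$, both in distributions and locally in measure.
\end{lem}
\begin{proof}
For $\chi\in C_c^\infty(U)$, the functions $\chi F_j$ satisfy the same hypotheses on $\R^m$, with $\chi E_j$ and $\chi Y_j+F_j\nabla\chi-E_j\nabla\chi$ in place of $E_j$ and $Y_j$. We can then mollify so that $\chi F_j$ changes by at most $1/j$ in $L^1$. By a diagonal argument, it suffices to treat smooth data with support in a fixed compact set.

Let $G$ be the kernel of $(1-\Delta)^{-1}$. Then
\[
 F_j=G*F_j-\partial_iG*(Y_j)_i-\partial_i\partial_{i'}(1-\Delta)^{-1}(E_j)_{ii'}.
\]
Since $G,\nabla G\in L^1(\R^m)$, the first two terms are precompact in $L^1$ by the Kolmogorov--Riesz criterion. The last term tends to zero in distributions, by duality. It also tends to zero in measure, because the multiplier $\xi_i\xi_{i'}/(1+|\xi|^2)$ is of weak type $(1,1)$ by the Mikhlin theorem \cite[Theorem~6.2.7]{Grafakos}. Fatou's lemma gives $F\in L^1(U)$.
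\end{proof}

\section{A dichotomy for the height excess}\label{sec:dich}

For $\va>0$, define the variance of the energy on a slice by
\[
 V_\va(z)=\inf_{a\in\R^2}\int_{D_\va}|y-a|^2e(z,y)\dd y.
\]
The next theorem is the main step of the paper. It is essential that $\gamma$ does not depend on $\va$.

\begin{thm}\label{thm:dich}
There is $C_0=C_0(n)$, and for every $\rho\in(0,\frac14]$ there is $\gamma=\gamma(n,\rho)>0$, with the following property. For all $\va\in(0,1)$ and $\Lambda<\infty$ there is $\delta=\delta(n,N,\Lambda,\rho,\va)>0$ such that, if $u:B_8\to N$ is a stationary harmonic map with
\[
 \mu(B_2)\geq\va_0,\qquad\mu(B_8)\leq\Lambda,\qquad\eta^2:=\int_{B_8}|y|^2\dd\mu\leq\delta^2,
\]
then at least one of the following holds:
\begin{enumerate}
\item $\beta(0,\rho)\leq C_0\rho\eta$;
\item $|\{z\in B_2^m:V_\va(z)\geq\gamma\eta^2\}|\geq\gamma$.
\end{enumerate}
\end{thm}

Throughout this section, $u_j$ is a sequence satisfying these hypotheses with a fixed $\Lambda$ and with $\eta_j\to0$. Note that $\eta_j>0$. We put $L=\{y=0\}$ and pass to subsequences freely. By Lemma~\ref{lem:flat}, there is $\Theta>0$ with
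\begin{equation}\label{eq:iso}
 A_j\dd x\wto\tfrac\Theta2\,\Pi_{L^\perp}\,\cH^m\llcorner L\quad\text{in }B_8.
\end{equation}

\subsection{The limit away from the plane}
By Lemma~\ref{lem:poincare}, there are constants $c_j$ such that the maps $v_j=(u_j-c_j)/\eta_j$ are bounded in $L^2(\cC_5)$.

\begin{lem}\label{lem:outer}
We have
\begin{equation}\label{eq:tilt}
 \int_{\cC_4}|\nabla_zv_j|^2\leq C_n.
\end{equation}
The maps $v_j$ converge in $C^\infty_{\rm loc}(\cC_5\setminus L)$ to a harmonic function $v$, and
\[
 v\in L^2(\cC_5),\qquad\int_{\cC_5\setminus L}|y|^2|\nabla v|^2\leq1,\qquad\int_{\cC_4\setminus L}\left(|\nabla_zv|^2+|\partial_\tau v|^2\right)<\infty.
\]
\end{lem}
\begin{proof}
Let $\chi=\chi_1(z)\chi_2(y)\in C_c^\infty(\cC_5)$ be a cutoff equal to one on $\cC_4$. Test \eqref{eq:stat} with $\chi^2(0,y)$. Since $T_{\alpha\alpha}=2|\nabla_zu|^2$ and $|\nabla_y\chi|\leq C_n|y|$, we obtain
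\[
 2\int\chi^2|\nabla_zu_j|^2\leq C_n\int\chi|y||\nabla u_j||\nabla_zu_j|+C_n\eta_j^2.
\]
Young's inequality gives \eqref{eq:tilt}. The smooth convergence follows from \eqref{eq:away}, and $v$ is harmonic because $|\Delta v_j|\leq C\eta_j|\nabla v_j|^2$. Fatou's lemma gives all the bounds except the one for $\partial_\tau v$.

The function $w=y_1\partial_{y_2}v-y_2\partial_{y_1}v=|y|\partial_\tau v$ is harmonic off $L$, belongs to $L^2(\cC_5)$, and has zero mean on each circle around $L$. Let $\varphi\in C_c^\infty(\cC_5)$ and let $\bar\varphi$ be its average over these circles. Let $\chi_t(y)$ be a cutoff at scale $t$, equal to one on $D_{t/2}$ and supported in $D_t$. Then
\[
 \int w\Delta\varphi=\int w\Delta(\varphi-\bar\varphi)=\int w\,\Delta\big(\chi_t(\varphi-\bar\varphi)\big).
\]
Since $\varphi-\bar\varphi$ vanishes on $L$, the last Laplacian is $O(t^{-1})$. It is supported in $\{|y|\leq t\}$, so it is bounded in $L^2$. Hence the integral tends to zero with $t$. Thus $w$ is harmonic across $L$. It vanishes on $L$ because its circular means vanish, and so $\partial_\tau v=w/|y|$ is bounded on $\cC_4\setminus L$.
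\end{proof}

Choose $t_j\to0$ so slowly that
\begin{equation}\label{eq:slow}
 \eta_jt_j^{-3}\to0,\qquad\sup_{\cC_4\cap\{|y|\geq t_j/2\}}|\nabla v_j-\nabla v|\to0.
\end{equation}
Fix a smooth non-increasing function $\psi$, equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$, and put $\psi_j(y)=\psi(|y|/t_j)$. Let $\mathcal A_j=\cC_4\cap\{t_j/2\leq|y|\leq t_j\}$. The definition of $\eta_j$ gives
\begin{equation}\label{eq:outmass}
 \mu_j\big(\cC_4\cap\{|y|\geq t_j/2\}\big)\leq4\eta_j^2t_j^{-2},
\end{equation}
while \eqref{eq:slow} and Lemma~\ref{lem:outer} give
\begin{equation}\label{eq:annulus}
 \int_{\mathcal A_j}\left(|\nabla_zv_j|^2+|\partial_\tau v_j|^2+|y|^2|\nabla v_j|^2\right)\to0.
\end{equation}

\subsection{Moments of the slices}
For $z\in B_4^m$, set
\[
 M_j^0=\int\psi_je_j\dd y,\qquad M^1_j=\eta_j^{-1}\int\psi_j\,y\,e_j\dd y,\qquad M^2_j=\eta_j^{-2}\int\psi_j|y|^2e_j\dd y.
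\]

\begin{lem}\label{lem:moments}
There are a harmonic function $f:B_4^m\to\R^2$ and a function $\sigma\geq0$ such that
\begin{equation}\label{eq:moments}
 M^0_j\to\Theta,\qquad M^1_j\to\Theta f,\qquad M^2_j\to\Theta|f|^2+\sigma
\end{equation}
in distributions and locally in measure on $B_4^m$, and $\int_{B_4^m}(\Theta|f|^2+\sigma)\leq1$. Moreover, for $0\leq\zeta\in C_c^\infty(B_4^m)$,
\begin{equation}\label{eq:lsc}
 \liminf_j\,2\int\zeta\psi_j|\nabla_zv_j|^2\dd x\geq\Theta\int\zeta|\nabla f|^2\dd z=\frac\Theta2\int|f|^2\Delta\zeta\dd z.
\end{equation}
\end{lem}
\begin{proof}
The $L^1$ norms of the three moments are at most $\Lambda$, $\sqrt\Lambda$ and $1$. Apply \eqref{eq:slice} with
\[
 g=\psi_j,\qquad g=\eta_j^{-1}\psi_jy_\alpha,\qquad g=\eta_j^{-2}\psi_j|y|^2.
\]
By \eqref{eq:tilt}, the matrices $\int gA_{j,ii'}\dd y$ have $L^1$ norms $O(\eta_j^2)$, $O(t_j\eta_j)$ and $O(t_j^2)$, respectively. The gradients of these three functions $g$ are bounded by $C/t_j$, $C/\eta_j$ and $C|y|/\eta_j^2$. Since $|A_{j,i\alpha}|\leq|\nabla_zu_j||\nabla u_j|$, the Cauchy--Schwarz inequality shows that the last term of \eqref{eq:slice} has $L^1$ norm $O(\eta_j/t_j)$, $O(1)$ and $O(1)$.

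Lemma~\ref{lem:allard} therefore applies to each moment. The limit of $M_j^0$ is $\Theta$, by \eqref{eq:iso} and \eqref{eq:outmass}, and we define $f$ and $\sigma$ by \eqref{eq:moments}. The inequality $|M_j^1|^2\leq M^0_jM^2_j$ gives $\sigma\geq0$, and Fatou's lemma gives the integral bound.

Put $P_{j,i\alpha}=-2\eta_j^{-1}\int\psi_jA_{j,i\alpha}\dd y$. In \eqref{eq:slice} with $g=\eta_j^{-1}\psi_jy_\alpha$, the term containing $\nabla\psi_j$ has $L^1$ norm $O(\eta_j/t_j)$, by \eqref{eq:tilt} and \eqref{eq:outmass}. Hence
\begin{equation}\label{eq:P}
 P_{j,i\alpha}\to\Theta\,\partial_if_\alpha\quad\text{in }\mathcal D'(B_4^m).
\end{equation}
Next test \eqref{eq:stat} with $\zeta(z)\psi_j(y)$ times the unit vector in the direction $y_\alpha$. This gives
\[
 \Big|\int P_{j,i\alpha}\,\partial_i\zeta\dd z\Big|\leq C_\zeta\,\eta_j^{-1}t_j^{-1}\mu_j(\mathcal A_j)\leq C_\zeta\,\eta_jt_j^{-3}\to0.
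\]
Thus $f$ is harmonic. Finally, expand the square in
\[
 0\leq\sum_i\int\zeta\psi_j\left|\partial_iv_j+\partial_if_\alpha\,\partial_\alpha u_j\right|^2\dd x.
\]
The mixed term converges to $-\Theta\int\zeta|\nabla f|^2$, by \eqref{eq:P}. The term $\int\zeta\psi_j\,\partial_if_\alpha\partial_if_{\alpha'}A_{j,\alpha\alpha'}$ converges to $\frac\Theta2\int\zeta|\nabla f|^2$, by \eqref{eq:iso} and \eqref{eq:outmass}. This proves \eqref{eq:lsc}.
\end{proof}

\subsection{Subharmonicity of the variance}
We now show that $\sigma$ controls the singularity of $v$. Put $\bar\sigma=\int_{B_2^m}\sigma\dd z\leq1$.

\begin{lem}\label{lem:variance}
The function $\sigma$ is subharmonic, and $\sigma\leq C_n$ almost everywhere on $B_2^m$. For $0<\rho\leq\frac14$,
\begin{equation}\label{eq:vdecay}
 \int_{B_\rho\setminus L}|y|^2|\nabla v|^2\leq C_n\left(\rho^{n+2}+\bar\sigma\right).
\end{equation}
\end{lem}
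\begin{proof}
Let $0\leq\zeta\in C_c^\infty(B_4^m)$ and test \eqref{eq:stat} with
\[
 X=\psi_j(y)\left(-\tfrac12|y|^2\nabla\zeta(z),\ \zeta(z)y\right).
\]
The two terms $\pm\psi_jT_{i\alpha}y_\alpha\partial_i\zeta$ cancel. Using $\partial_r\psi_j=-|\nabla\psi_j|$ and omitting the index of $u_j$, we find
\[
\begin{aligned}
 T:\nabla X={}&2\zeta\psi_j|\nabla_zu|^2+\zeta|y||\nabla\psi_j|\left(|\partial_ru|^2-|\partial_\tau u|^2-|\nabla_zu|^2\right)\\
 &-\tfrac12\psi_j|y|^2e\,\Delta\zeta+\psi_j|y|^2A_{ii'}\partial_i\partial_{i'}\zeta-|y|^2|\nabla\psi_j|\,\partial_i\zeta\,\langle\partial_ru,\partial_iu\rangle.
\end{aligned}
\]
Integrate and divide by $\eta_j^2$. The term with $A_{ii'}$ is $O(t_j^2)$ by \eqref{eq:tilt}. The last term and the two negative terms in the bracket tend to zero by \eqref{eq:annulus}, because $|y||\nabla\psi_j|\leq C$. Hence
\[
 \frac12\int M^2_j\Delta\zeta\dd z=2\int\zeta\psi_j|\nabla_zv_j|^2\dd x+\int\zeta|y||\nabla\psi_j||\partial_rv_j|^2\dd x+o(1).
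\]
By \eqref{eq:moments} and \eqref{eq:lsc}, the contributions of $f$ cancel in the limit. With \eqref{eq:slow} we obtain
\begin{equation}\label{eq:key}
 \limsup_j\int\zeta|y||\nabla\psi_j||\partial_rv|^2\dd x\leq\frac12\int\sigma\Delta\zeta\dd z.
\end{equation}
In particular $\Delta\sigma\geq0$, and the mean value inequality gives $\sigma\leq C_n$ on $B_2^m$.

Now fix $0\leq\zeta\in C_c^\infty(B_2^m)$ equal to one on $B_1^m$, so that the right side of \eqref{eq:key} is at most $C_n\bar\sigma$. For $\varphi\in C_c^\infty(\cC_1;\R^d)$, Green's formula gives
\[
 \int(1-\psi_j)\langle v,\Delta\varphi\rangle=\int\partial_r\psi_j\left(\langle v,\partial_r\varphi\rangle-\langle\partial_rv,\varphi\rangle\right).
\]
The first term on the right tends to zero, since $v\in L^2$ and $\nabla\psi_j$ is bounded in $L^2(\cC_1)$ with shrinking support. For the second we use the Cauchy--Schwarz inequality, \eqref{eq:key}, and $\int_{\R^2}|y|^{-1}|\nabla\psi_j|\dd y=2\pi$. The result is
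\[
 \Big|\int\langle v,\Delta\varphi\rangle\Big|\leq C_n\bar\sigma^{\frac12}\,\|\varphi(\cdot,0)\|_{L^2(B_1^m)}.
\]
Thus $\Delta v=q\,\cH^m\llcorner L$ in $\cC_1$, for some $q\in L^2(B_1^m;\R^d)$ with $\|q\|_2^2\leq C_n\bar\sigma$.

Let $v'$ be the Newtonian potential of this measure. Since $n-1=m+1$,
\[
 |y||\nabla v'(z,y)|\leq C_n\int_{B_1^m}\frac{|y|}{(|y|^2+|z-z'|^2)^{\frac{m+1}2}}\,|q(z')|\dd z'.
\]
The kernel has an $L^1(\R^m)$ norm independent of $y$, so $\int_{\cC_1}|y|^2|\nabla v'|^2\leq C_n\bar\sigma$. The function $v''=v-v'$ is harmonic on $\cC_1$ and satisfies $\int_{\cC_1}|y|^2|\nabla v''|^2\leq C_n$. Applying \eqref{eq:wmean} to $|\nabla v''|^2$ gives $|\nabla v''|\leq C_n$ on $B_{1/4}$. These two bounds prove \eqref{eq:vdecay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Let $f_1$ be the first order Taylor polynomial of $f$ at the origin. Since $f$ is harmonic and $\Theta\int|f|^2\leq1$, we have $\Theta|f-f_1|^2\leq C_n|z|^4$ on $B_1^m$. Using the plane $\{y=\eta_jf_1(z)\}$ in \eqref{eq:beta} gives
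\[
 \frac{\rho^n\beta_j(0,\rho)^2}{\eta_j^2}\leq\eta_j^{-2}\int_{B_\rho}|y-\eta_jf_1(z)|^2\,\big(\psi_j+(1-\psi_j)\big)\,e_j\dd x.
\]
Let $\zeta\in C_c^\infty(B^m_{2\rho})$ satisfy $0\leq\zeta\leq1$ and $\zeta=1$ on $B_\rho^m$. The part with $\psi_j$ is at most
\[
 \int\zeta\left(M^2_j-2f_1\cdot M^1_j+|f_1|^2M^0_j\right)\dd z\to\int\zeta\left(\Theta|f-f_1|^2+\sigma\right)\dd z\leq C_n\rho^{n+2}+\bar\sigma.
\]
On the support of $1-\psi_j$ we have $|y-\eta_jf_1|\leq2|y|$ for large $j$. The remaining part is therefore controlled by \eqref{eq:slow} and \eqref{eq:vdecay}. Altogether, with $C'=C'(n)$,
\begin{equation}\label{eq:limdecay}
 \limsup_j\frac{\rho^n\beta_j(0,\rho)^2}{\eta_j^2}\leq C'\left(\rho^{n+2}+\bar\sigma\right).
\end{equation}

Suppose now that alternative (2) fails for every $u_j$, with fixed $\va$ and $\gamma$. When $t_j\leq\va$ and $M_j^0(z)>0$,
\[
 \eta_j^{-2}V_{\va,j}(z)\geq M_j^2(z)-\frac{|M_j^1(z)|^2}{M^0_j(z)}.
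\]
By Lemma~\ref{lem:moments}, the right side converges to $\sigma$ in measure on $B_2^m$. Hence $|\{\sigma>2\gamma\}\cap B_2^m|\leq\gamma$. Since $\sigma\leq C_n$ on $B_2^m$, we obtain $\bar\sigma\leq C''\gamma$ with $C''=C''(n)$.

Set $\gamma=\rho^{n+2}/C''$ and $C_0^2=3C'$. If no $\delta$ existed for some $\va$ and $\Lambda$, there would be a sequence as above for which both alternatives fail. Then \eqref{eq:limdecay} would give $\limsup_j\beta_j(0,\rho)^2/\eta_j^2\leq2C'\rho^2$, so that (1) holds for large $j$. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:all}}\label{sec:proof}

Fix $u$ as in Theorem~\ref{thm:main} and $0<p\leq1$. Unless stated otherwise, constants in this section depend on $n$, $N$, $\Lambda$ and $p$. By \eqref{eq:mono},
\begin{equation}\label{eq:upper}
 \theta(x,r)\leq4^m\Lambda\qquad(x\in B_{7/4},\ 0<r\leq\tfrac14).
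\end{equation}

Let $k_0$ be the least integer with $2^{-k_0}\sqrt n\leq\frac1{100}$. For $k\geq k_0$, let $\cD_k$ be the family of half-open dyadic cubes $Q$ of side $\ell(Q)=2^{-k}$, and let $\cD=\bigcup_{k\geq k_0}\cD_k$. Call $x\in Q\cap B_{3/2}$ an \emph{active point} of $Q$ if $\theta(x,\ell(Q))\geq\va_0$, and call $Q$ active if it has such a point. Define
\[
 b(Q)=\sup\{\beta(x,\ell(Q)):x\text{ is an active point of }Q\},
\]
with $b(Q)=0$ if $Q$ is not active. By \eqref{eq:betatriv} and \eqref{eq:upper}, $b(Q)\leq C$. We shall prove the following estimate.

\begin{thm}\label{thm:sum}
We have $\displaystyle\sum_{Q\in\cD,\ Q\cap B_1\neq\emptyset}b(Q)^p\,\ell(Q)^m\leq C$.
\end{thm}

\subsection{Counting cubes}
Choose one active point in each active cube of $\cD_k$. The balls of radius $2^{-k}$ around these points have overlap at most $3^n$, and each has energy at least $\va_02^{-km}$. With \eqref{eq:upper}, this gives a constant $C_*=C_*(n,N,\Lambda)$ such that
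\begin{equation}\label{eq:count}
 \sum_{Q\in\cD_k\text{ active}}\ell(Q)^m\leq C_*,\qquad\sum_{Q\in\cD_k\text{ active},\ Q\subset P}\ell(Q)^m\leq C_*\ell(P)^m\quad(P\in\cD).
\end{equation}

Cubes with a definite excess can be summed over all generations. This is a soft form of the best approximation estimate of \cite{NVReif}.

\begin{lem}\label{lem:packing}
For every $\delta>0$, we have $\sum_{Q\in\cD,\ b(Q)>\delta}\ell(Q)^m\leq C(n,N,\Lambda,\delta)$.
\end{lem}
\begin{proof}
Put $W(x',r)=r^{-n}\int_{B_r(x')}|(x''-x')\cdot\nabla u(x'')|^2\dd x''$. By \eqref{eq:mono} and \eqref{eq:upper},
\begin{equation}\label{eq:Wsum}
 \sum_{k\geq k_0}W(x',2^{2-k})\leq C\qquad(x'\in B_{7/4}).
\end{equation}
We claim that there is $c=c(n,N,\Lambda,\delta)>0$ such that
\begin{equation}\label{eq:Wlow}
 \int_{B_{2r}(x)}W(x',4r)\dd\mu(x')\geq cr^m
\end{equation}
whenever $x\in B_{3/2}$, $r\leq2^{-k_0}$, $\theta(x,r)\geq\va_0$ and $\beta(x,r)>\delta$.

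If not, rescaling gives stationary harmonic maps $u_j$ on $B_2$ with bounded energy, $\mu_j(B_1)\geq\va_0$, $\beta_j(0,1)>\delta$, and
\[
 \int_{B_2}\int_{B_2}|(x''-x')\cdot\nabla u_j(x'')|^2\dd x''\dd\mu_j(x')\to0.
\]
Take a weak limit $A_\infty=H\mu_\infty$ of $A_j\dd x$, where $\mu_\infty=\tr A_\infty\neq0$ and $H\geq0$. For $\mu_\infty$-almost every $x''$, we have $H(x'')(x''-x')=0$ for all $x'\in\supp\mu_\infty$. Thus $A_\infty$ annihilates all directions of the affine span of $\supp\mu_\infty$. By Lemma~\ref{lem:flat}, this span is an $m$-plane. Hence $\beta_j(0,1)\to0$, which is a contradiction.

Apply \eqref{eq:Wlow} at a suitable active point of each cube with $b(Q)>\delta$. In each generation the balls $B_{2r}(x)$ have bounded overlap and lie in $B_{7/4}$. Summing and using \eqref{eq:Wsum} proves the lemma.
\end{proof}

\subsection{The variance of a slice}
The next lemma follows the concentration along a fixed slice from one scale to the next.

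\begin{lem}\label{lem:track}
There are $\kappa=\kappa(n,N,\Lambda)>0$ and $C=C(n,N)$ with the following property. Let $x=(z,a)$, and consider any stationary harmonic map $u:B_{4s}(x)\to N$ with
\[
 \theta(x,s)\geq\va_0,\quad\theta(x,4s)\leq4^m\Lambda,\quad\beta(x,4s)\leq\kappa,\quad s^{-m}\int_{B_{4s}(x)}|\nabla_zu|^2\leq\kappa.
\]
Then there is $a'\in\R^2$ with $|a'-a|\leq s$ such that $\theta((z,a'),s/2)\geq\va_0$ and
\[
 |\nabla u(z,y)|\leq Cs^{-1}\beta(x,4s)\qquad\text{for }y\in D_{2s}(a)\setminus D_s(a').
\]
\end{lem}
\begin{proof}
Take $x=0$ and $s=1$, and let $u_j$ satisfy the hypotheses with $\kappa_j\to0$. The planes $L_j$ that realize $\beta_j(0,4)$ meet $B_2$ for large $j$. Along a subsequence they converge to a plane $L$, which carries a non-zero limit of $\mu_j$ and meets $\overline B_1$. Since $\nabla_zu_j\to0$ in $L^2$, the formula for $A$ in Lemma~\ref{lem:flat} shows that $L=\{y=a'\}$, with $|a'|\leq1$. The same lemma gives
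\[
 \theta_j((0,a'),\tfrac12)\to\omega_m\Theta\geq2\va_0.
\]
For large $j$, all points $(0,y)$ with $y\in D_2\setminus D_1(a')$ have distance at least $\frac12$ from $L_j$. There \eqref{eq:away}, on balls of radius $\frac14$, gives the gradient bound with a constant depending only on $n$ and $N$. So the conclusion holds with this constant for large $j$, and the lemma follows by contradiction.
\end{proof}

We can now state the two-sided inequality. Write $3P$ for the union of a dyadic cube $P$ and its neighbors of the same size.

\begin{prop}\label{prop:twosided}
There is $C_1=C_1(n)$, and for every integer $h\geq8$ there is $K_h=K_h(n,N,\Lambda,p)$, with the following property. For every integer $J\geq3$ there is $\delta=\delta(n,N,\Lambda,h,J)>0$ such that, if $P\in\cD_k$ meets $B_{5/4}$ and $b(P)\leq\delta$, then every $Q\in\cD_{k+h}$ with $Q\subset P$ satisfies
\begin{equation}\label{eq:twosided}
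 b(Q)^p\leq(C_12^{-h})^p\,b(P)^p+K_h\sum_{j\geq J}2^{-j(m+p)}\sum_{Q'\in\cD_{k+j},\ Q'\subset3P}b(Q')^p.
\end{equation}
\end{prop}
\begin{proof}
Let $x$ be an active point of $Q$. By monotonicity it is an active point of $P$. Rescale the map and the cubes so that $\ell(P)=16$, and put $r=\ell(Q)=2^{4-h}\leq\frac1{16}$. Let $L$ realize $\beta(x,16)\leq b(P)\leq\delta$. Since $\mu(B_r(x))\geq\va_0r^m$, we have $\dist(x,L)\leq2r$ for small $\delta$.

Choose orthonormal coordinates in which $L=\{y=0\}$ and the origin is the point of $L$ nearest to $x$. Then $B_r(x)\subset B_{4r}$ and $B_8\subset B_{16}(x)$. Moreover,
\[
 \mu(B_2)\geq\theta(x,1)\geq\va_0,\qquad\mu(B_8)\leq\Lambda':=64^m\Lambda,\qquad\eta^2:=\int_{B_8}|y|^2\dd\mu\leq16^nb(P)^2.
\]
Apply Theorem~\ref{thm:dich} with $\rho=4r$ and $\va=2^{-J}$. In case (1), \eqref{eq:betatriv} gives $\beta(x,r)\leq C_12^{-h}b(P)$.

Suppose that case (2) holds. For the rest of this proof, $C$ may depend on $h$ but not on $J$. By Lemma~\ref{lem:flat} and compactness, we may take $\delta$ so small that
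\[
 \theta((z,0),\va)\geq\va_0\quad\text{for all }z\in B_2^m.
\]
Let $G$ be the set of points $z\in B_2^m$ for which
\[
 V_\va(z)\geq\gamma\eta^2,\qquad\int_{D_1}e(z,y)\dd y\leq\frac{4\Lambda'}\gamma,\qquad\sup_{0<s\leq\va}s^{-m}\int_{B^m_{4s}(z)\times D_1}|\nabla_zu|^2\leq\kappa.
\]
The second condition excludes a set of measure at most $\gamma/4$. By \eqref{eq:tilt} and the weak type estimate for the maximal function on $\R^m$, the third excludes a set of measure at most $C_n\eta^2/\kappa$. Hence $|G|\geq\gamma/2$ for small $\delta$.

Fix $z\in G$, and put $s_l=2^{-l}\va$ and $a_0=0$. Suppose that $a_l$ has been chosen with $|a_l|\leq2\va-2s_l$ and $\theta((z,a_l),s_l)\geq\va_0$. Write $\beta_l=\beta((z,a_l),4s_l)$. If $\beta_l>\kappa$, we stop. Otherwise Lemma~\ref{lem:track} provides the next point $a_{l+1}$.

The discs $U_l=D_{2s_l}(a_l)$ are nested, so there is a point $a$ in all their closures. Whenever $a_{l+1}$ is defined, the gradient bound of Lemma~\ref{lem:track} gives
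\[
 \int_{U_l\setminus U_{l+1}}|y-a|^2e(z,y)\dd y\leq Cs_l^2\beta_l^2.
\]
If the process stops at the index $l$, then
\[
 \int_{U_l}|y-a|^2e(z,y)\dd y\leq16s_l^2\cdot\frac{4\Lambda'}\gamma\leq Cs_l^2\beta_l^2,
\]
because $\beta_l>\kappa$. If it never stops, the discs shrink to a point. In both cases $\gamma\eta^2\leq V_\va(z)\leq C\sum_ls_l^2\beta_l^2$. Since $p\leq2$, it follows that
\[
 \eta^p\leq C\sum_ls_l^p\beta_l^p.
\]

Let $Q'$ be the cube of side $4s_l$ that contains $(z,a_l)$. In the original scale $Q'\in\cD_{k+j}$ with $j=J+l+2$, the point lies in $B_{3/2}$, and $Q'\subset3P$. The point is active for $Q'$, so $\beta_l\leq b(Q')$. Let $\pi$ be the orthogonal projection onto $L$. We have shown that, for every $z\in G$,
\[
 \eta^p\leq C\sum_{j\geq J}2^{-jp}\sum_{Q'\in\cD_{k+j},\ Q'\subset3P}b(Q')^p\,\mathbf 1_{\pi(Q')}(z).
\]
Integrate over $G$ and use $|\pi(Q')|\leq C_n2^{-jm}$. Since $\beta(x,r)\leq r^{-n/2}\eta$, this bounds $\beta(x,r)^p$ by the last term of \eqref{eq:twosided}. Taking the supremum over $x$ completes the proof.
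\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Take $\chi\in C_c^\infty(B_{5/4})$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$. Put $\chi_Q=\sup_Q\chi$ and
\[
 S_k=\sum_{Q\in\cD_k}\chi_Q\,b(Q)^p\ell(Q)^m.
\]
By \eqref{eq:count}, $S_k\leq C$. We fix the parameters in the following order. First choose $h$ with $C_*(C_12^{-h})^p\leq\frac14$. Then choose $J$ so that the numbers $c_j=3^nC_*K_h2^{-jp}$ satisfy $\sum_{j\geq J}c_j\leq\frac14$. Finally take $\delta$ from Proposition~\ref{prop:twosided}, and put
\[
 R_k=\sum_{P\in\cD_k,\ b(P)>\delta}\ell(P)^m.
\]

Group the cubes $Q\in\cD_{k+h}$ according to their ancestors $P\in\cD_k$. By \eqref{eq:count},
\[
 S_{k+h}\leq C_*\sum_{P\in\cD_k}\chi_P\,\ell(P)^m\max_{Q\in\cD_{k+h},\ Q\subset P}b(Q)^p.
\]
We use $b(Q)\leq C$ when $b(P)>\delta$, and \eqref{eq:twosided} otherwise. If $Q'\subset3P$, then $\chi_P\leq\chi_{Q'}+C2^{-k}$, and each $Q'$ lies in $3^n$ of the sets $3P$. With the first bound in \eqref{eq:count}, we obtain
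\[
 S_{k+h}\leq\frac14S_k+\sum_{j\geq J}c_jS_{k+j}+CR_k+C2^{-k}.
\]
Sum this over $k_0\leq k\leq K$, and write $\Sigma_K=\sum_{k=k_0}^KS_k$. Because $0\leq S_k\leq C$, a shift of the index by $j$ changes this sum by at most $Cj$. Therefore
\[
 \Sigma_K-Ch\leq\frac12\Sigma_K+C\sum_{j\geq J}jc_j+C\sum_{k\geq k_0}R_k+C.
\]
The first series converges, and the second is bounded by Lemma~\ref{lem:packing}. Hence $\Sigma_K\leq C$ for all $K$, which proves the theorem.
\end{proof}

\subsection{The derivative estimates}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
For $x\in B_1\setminus\Sing(u)$, let $\ell(x)$ be the largest number $\ell\in\{2^{-k}:k\geq k_0\}$ with $\theta(x,\ell)<\va_0$. By \eqref{eq:epsreg}, $r_u(x)\geq c\,\ell(x)$. Conversely, $\theta(x,s)\leq C_ns^2r_u(x)^{-2}$ for $s\leq r_u(x)$, so $\ell(x)\geq c\,r_u(x)$.

Lemma~\ref{lem:linear} now gives
\[
 r_u(x)^k|\nabla^ku(x)|\leq C_k\,\beta(x,\ell(x))\leq C_k.
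\]
In particular it suffices to treat $p\leq1$. If $\ell(x)=2^{-k_0}$, the integrand of \eqref{eq:all} is bounded. Otherwise $x$ is an active point of the cube $Q\ni x$ of side $2\ell(x)$, and $\beta(x,\ell(x))\leq2^{n/2}b(Q)$. In both cases the integrand is at most
\begin{equation}\label{eq:pointwise}
 C_k+C_k\sum_{Q\in\cD,\ Q\ni x}b(Q)^p\,\ell(Q)^{-2}.
\end{equation}
Since $|Q|\,\ell(Q)^{-2}=\ell(Q)^m$, integration over $B_1$ and Theorem~\ref{thm:sum} give \eqref{eq:all}. The last assertion is the case $p=2/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=2$, $p=1$ of \eqref{eq:all} bounds the classical Hessian in $L^1(B_1\setminus\Sing(u))$. Since $\cH^{n-1}(\Sing(u))=0$, almost every line parallel to a coordinate axis misses $\Sing(u)$. Integration by parts along these lines shows that the classical Hessian is the distributional one.
\end{proof}

\begin{cor}\label{cor:hardy}
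Let $\varphi\in C_c^\infty(B_1)$ and $\varphi_r=r^{-n}\varphi(\cdot/r)$. Under the hypotheses of Theorem~\ref{thm:main},
\[
 \int_{B_1}\sup_{0<r<1/2}|\varphi_r*\nabla^2u|\dd x\leq C(n,N,\Lambda,\varphi).
\]
\end{cor}
\begin{proof}
We bound the integrand at a regular point $x$ by \eqref{eq:pointwise} with $p=1$. Radii $r\leq\ell(x)/4$ are covered by Lemma~\ref{lem:linear}, and radii $r\geq2^{-k_0-4}$ by the boundedness of $u$. For the other radii we use
\[
 |\varphi_r*\nabla^2u|(x)\leq Cr^{-2}\inf_{c\in\R^d}\fint_{B_r(x)}|u-c|\leq Cr^{-2}\beta(x,8r).
\]
Here the second inequality is the usual Poincar\'e inequality if the plane realizing $\beta(x,8r)$ has distance at least $2r$ from $x$. Otherwise it follows from Lemma~\ref{lem:poincare} on a cylinder of radius $3r$ around that plane. Finally, $x$ is an active point of the cube $Q\ni x$ with $8r\leq\ell(Q)<16r$, so $\beta(x,8r)\leq Cb(Q)$.
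\end{proof}

\section{Explicit solutions and limits of the estimates}\label{sec:examples}

Let $\Phi:\R^2\to S^2$ be the inverse stereographic projection, and let $u_\lambda(z,y)=\Phi(y/\lambda)$ with $\lambda\to0$. These are smooth harmonic maps with
\[
 |\nabla u_\lambda|^2=|\Delta u_\lambda|=\frac{8\lambda^2}{(\lambda^2+|y|^2)^2},
\]
so their energies on $B_2$ are bounded.

\subsection{The exponents}
If $p>2/k$, scaling gives $\int_{B_1}|\nabla^ku_\lambda|^p\geq c\lambda^{2-kp}\to\infty$. Likewise,
\[
 \int_{B_1}|\Delta u_\lambda|\log(2+|\Delta u_\lambda|)\dd x\geq c|\log\lambda|.
\]
Thus Theorem~\ref{thm:main} cannot be reached through an $L\log L$ bound, in contrast with the Liouville equation. On $B_1$ the regularity scale of $u_\lambda$ is comparable to $\lambda+|y|$. Hence $\int_{B_1}r_{u_\lambda}^{-2}$ is comparable to $|\log\lambda|$, and \eqref{eq:all} fails for $p=0$.

\subsection{The second alternative}
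For fixed $r$ and small $\lambda$, symmetry shows that $\beta(0,r)$ is realized by the plane $\{y=0\}$. As $\lambda\to0$,
\[
 \beta(0,r)^2\sim16\pi\omega_m\,r^{-2}\lambda^2|\log\lambda|,\qquad V_\va(z)\sim16\pi\lambda^2|\log\lambda|.
\]
The excess grows like $r^{-1}$ as $r$ decreases, so alternative (2) cannot be removed from Theorem~\ref{thm:dich}. In this example $v$ is constant, $f=0$, and $\sigma$ is a positive constant.

\section{Blow-up analysis in arbitrary dimension}\label{sec:blowup}

We extract bubbles on slices in the manner of \cite{Lin,LR}, and use \eqref{eq:all} with $p=\frac12$ to discard everything else. We need two results of Sacks and Uhlenbeck \cite{SU}. A smooth harmonic map of finite energy from $\R^2$ minus finitely many points into $N$ extends smoothly to $S^2$. If it is non-constant, its energy is at least a positive constant depending only on $N$.

\begin{proof}[Proof of Theorem~\ref{thm:neck}]
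Write $D=D_{1/2}$.

\emph{Step 1: the slices.} By Lemma~\ref{lem:flat}, $\nabla_zu_j\to0$ in $L^2_{\rm loc}(B_2)$. By \eqref{eq:away}, $\nabla u_j\to0$ smoothly on compact subsets of $B_2\setminus\{y=0\}$. Hence \eqref{eq:slice} and Lemma~\ref{lem:allard} show that $\int_De_j(\cdot,y)\dd y\to\Theta$ in measure on $B_{1/2}^m$.

We also use $\cH^m(\Sing(u_j))=0$, the weak type estimate for the maximal function, and \eqref{eq:all} with $k=2$ and $p=\frac12$. They provide sets $G_j$ of the required size, a constant $M$, and numbers $\delta_j\to0$ such that for $z\in G_j$ the disc $\{z\}\times\overline D$ misses $\Sing(u_j)$ and
\begin{gather}
 \Big|\int_De_j(z,y)\dd y-\Theta\Big|+\sup_{0<s\leq1/2}s^{-m}\int_{B_s^m(z)\times D_1}|\nabla_zu_j|^2\leq\delta_j,\label{eq:good1}\\
 \int_{\{z\}\times D}\big(r_{u_j}^2|\nabla^2u_j|\big)^{\frac12}r_{u_j}^{-2}\dd y\leq M.\label{eq:good2}
\end{gather}
Fix $z_j\in G_j$, and put $w_j=u_j(z_j,\cdot)$, $r_j=r_{u_j}(z_j,\cdot)$ and $g_j=r_j^2|\nabla^2w_j|$. By \eqref{eq:good2},
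\begin{equation}\label{eq:necksmall}
 \int_{D\cap\{g_j\leq t\}}|\nabla^2w_j|\dd y\leq Mt^{\frac12}\qquad(t>0).
\end{equation}

\emph{Step 2: one bubble.} Call $(a_j,\lambda_j)$ a \emph{frame} if $a_j\in D$, $\lambda_j=r_j(a_j)$ and $\liminf_jg_j(a_j)>0$. Then $a_j\to0$, because $g_j\to0$ uniformly away from the origin. Also $\lambda_j\to0$, because the energy concentrates near every point of $\{y=0\}$.

The maps $\tilde u_j(x)=u_j((z_j,a_j)+\lambda_jx)$ have energy at most $CR^m$ on $B_R$ for large $j$, by \eqref{eq:mono}. By \eqref{eq:good1}, $\nabla_z\tilde u_j\to0$ in $L^2_{\rm loc}(\R^n)$. Hence \eqref{eq:slice} shows that their energy measures converge, along a subsequence, to $\mathrm dz\otimes\nu$ for a finite measure $\nu$ on $\R^2$. Let $Z$ be the finite set of atoms of $\nu$ with mass at least $\va_0/\omega_m$.

By \eqref{eq:epsreg}, a subsequence of $\tilde u_j$ converges smoothly on compact subsets of $\R^m\times(\R^2\setminus Z)$ to a harmonic map $\Phi(y)$ of finite energy. This map extends to $S^2$. Since $|\nabla\tilde u_j|\leq1$ on $B_1$, we have $0\notin Z$ and $|\nabla^2\Phi(0)|=\lim_jg_j(a_j)>0$. Thus $\Phi$ is non-constant. Put
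\[
 K_R=\{y\in\R^2:|y|\leq R,\ \dist(y,Z)\geq R^{-1}\},\qquad K_{R,j}=a_j+\lambda_jK_R.
\]
For fixed $R$ and large $j$, the ratio $r_j/\lambda_j$ is bounded above and below on $K_{R,j}$ by positive constants. The upper bound holds because $r_j$ is $1$-Lipschitz, and the lower bound follows from the smooth convergence.

\emph{Step 3: all bubbles.} Call two frames \emph{separated} if
\[
 \frac{\lambda_j}{\lambda_j'}+\frac{\lambda_j'}{\lambda_j}+\frac{|a_j-a_j'|}{\lambda_j}\to\infty.
\]
By Step 2, the sets $K_{R,j}$ of separated frames are disjoint for large $j$. So the bubbles of pairwise separated frames have total energy at most $\Theta$, and their number is bounded. After passing to a subsequence finitely many times, we obtain pairwise separated frames $(a^l_j,\lambda^l_j)$ to which no further separated frame can be added along any subsequence. Denote the corresponding objects by $\Phi_l$, $Z_l$, $K^l_R$ and $K^l_{R,j}$.

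We claim that for each $t>0$ there is $R$ such that
\begin{equation}\label{eq:exhaust}
 g_j\leq t\quad\text{on }D\setminus\bigcup_lK^l_{R,j}\quad\text{for all large }j.
\end{equation}
If not, along a subsequence there are $R_j\to\infty$ and $y_j\in D\setminus\bigcup_lK^l_{R_j,j}$ with $g_j(y_j)>t$. Then $(y_j,r_j(y_j))$ is a frame. By maximality, for some $l$ and along a further subsequence, $r_j(y_j)$ is comparable to $\lambda_j^l$ and $(y_j-a_j^l)/\lambda_j^l$ converges to a point $\xi\in\R^2$. The rescaled gradients are then bounded near $(0,\xi)$, so $\xi\notin Z_l$. This puts $y_j$ in $K^l_{R,j}$ for a fixed $R$, which is a contradiction.

\emph{Step 4: convergence.} Let $\Phi_{l,j}$ be the $l$-th summand in \eqref{eq:tree}. Smoothness at infinity gives $|\nabla^k\Phi_l(y)|\leq C(1+|y|)^{-k-1}$ for $k=1,2$, and so $\nabla^2\Phi_l\in L^1(\R^2)$. The $L^1$ norm of the Hessian is scale invariant in the plane. We use the smooth convergence on the disjoint sets $K^l_{R,j}$, and \eqref{eq:necksmall} and \eqref{eq:exhaust} on their complement. For each $t>0$ and all large $R$, this gives
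\[
 \limsup_j\int_D\Big|\nabla^2\Big(w_j-\sum_l\Phi_{l,j}\Big)\Big|\dd y\leq Mt^{\frac12}+\sum_l\int_{\R^2\setminus K^l_R}|\nabla^2\Phi_l|\dd y.
\]
Letting $R\to\infty$ and then $t\to0$ shows that the left side is zero. On $D\setminus D_{1/4}$, a subsequence of $w_j$ converges in $C^1$ to a constant $c\in N$, and $\Phi_{l,j}\to0$ in $C^1$. The Poincar\'e inequality now gives \eqref{eq:tree}.

The space $W^{2,1}(D)$ embeds into $C^0(\overline D)$ and into $H^1(D)$. The first embedding gives the uniform convergence. The second, together with the disjointness of the sets $K^l_{R,j}$, gives
\[
 \int_D|\nabla w_j|^2\dd y\to\sum_l\int_{\R^2}|\nabla\Phi_l|^2\dd y.
\]
Letting $s\to0$ in \eqref{eq:good1} shows that $\int_D|\nabla_zu_j(z_j,y)|^2\dd y\to0$. Hence the left side also tends to $\Theta$.
\end{proof}

We end with general sequences. Let $u_j:\Omega\to N$ be stationary harmonic maps with $u_j\wto u$ in $H^1$. By \cite{Lin}, along a subsequence,
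\[
 |\nabla u_j|^2\dd x\wto|\nabla u|^2\dd x+\Theta\,\cH^m\llcorner\Sigma,
\]
where $\Sigma$ is $m$-rectifiable and $\Theta$ is a positive function on $\Sigma$.

\begin{cor}\label{cor:identity}
For $\cH^m$-almost every $x\in\Sigma$ there are a subsequence, radii $s_j\to0$ and a rotation $O$ such that the maps $u_j(x+s_jO\,\cdot)$ satisfy the conclusion of Theorem~\ref{thm:neck} with the constant $\Theta(x)$. Thus $\Theta(x)$ is the total energy of finitely many bubbles at $x$, and no necks form between them.
\end{cor}
\begin{proof}
At $\cH^m$-almost every $x\in\Sigma$, the measure $\Theta\,\cH^m\llcorner\Sigma$ has an approximate tangent plane with multiplicity $\Theta(x)$, and $r^{-m}\int_{B_r(x)}|\nabla u|^2\to0$ as $r\to0$. Choose $O$ mapping $\{y=0\}$ onto this plane. A diagonal choice of radii and indices then gives a sequence that satisfies the hypothesis of Theorem~\ref{thm:neck}.
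\end{proof}

\end{document}
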